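# The Fyodorov–Simm conjecture and universality of the maximum of the characteristic polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the centred maximum of the log-characteristic polynomial over a bulk interval converges in law for one-cut β-ensembles with any β > 0, and for Wigner matrices whose entries take at least three values. The limit is a Gumbel variable shifted by the logarithm of a critical Gaussian multiplicative chaos. For Gaussian β-ensembles we treat the whole spectrum and compute the limit. For β = 2 it is the law conjectured by Fyodorov and Simm, and we express its one undetermined constant through the corresponding constant of the CUE. The main tool is a coupling of log-gases on macroscopic intervals.

## 1. Introduction

Fix $\beta>0$ and put
$$\gamma=\sqrt{2\beta},\qquad m_N=\sqrt{2/\beta}\,\big(\log N-\tfrac34\log\log N\big).$$
We consider two classes of random spectra $\lambda_1\le\dots\le\lambda_N$.

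* **β-ensembles.** The density is proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta e^{-\frac{\beta N}2\sum V(\lambda_i)}$, where $V$ satisfies the one-cut assumptions (A1)–(A4) of [BMP]. In particular $V$ is analytic, and the equilibrium density $\rho$ is positive inside one interval $[A,B]$, with square-root edges. The Gaussian β-ensemble (GβE) has $V=x^2/2$ and $[A,B]=[-2,2]$.
* **Wigner matrices.** $H$ is real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), with independent centred entries up to symmetry. The variables $\sqrt NH_{ij}$ have one fixed law of variance 1 for $i<j$, and one fixed law of positive variance for $i=j$, both with subexponential tails. In the complex case, the real and imaginary parts of an off-diagonal entry are i.i.d. We assume that $\operatorname{Re}H_{12}$ takes at least three values. Here $\rho$ is the semicircle density.

Set
$$\nu_N=\sum_i\delta_{\lambda_i}-N\rho\,dx,\qquad X_N(x)=\int\log|x-y|\,d\nu_N(y).$$
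As a distribution on $(A,B)$, $X_N$ converges in law to a Gaussian field $X$ with continuous mean $\bar X$ and covariance $\beta^{-1}(-\log|x-y|+R(x,y))$. For β-ensembles $R=\log\frac{B-A}4$, and for GβE $\bar X(x)=\frac14(\frac2\beta-1)\log(4-x^2)$. For Wigner matrices $R$ is a polynomial, and $\bar X,R$ depend only on $\beta$, the off-diagonal fourth moment and the diagonal variance.

Let $M$ be the critical chaos of $\gamma(X-\bar X)$, normalised as in Section 2. Let $\mathcal G$ be an independent standard Gumbel variable.

### Previous results

For the circular ensemble CβE, the conjecture of Fyodorov, Hiary and Keating [FHK] is settled up to the value of an additive constant. Chhaibi, Madaule and Najnudel [CMN] proved tightness of the centred maximum, and Paquette and Zeitouni [PZ] proved convergence in law. Lambert, Najnudel, Paquette and Zeitouni [LNPZ] identified the limit: for some $\kappa_\beta>0$,
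$$\gamma(\max X_N-m_N)\Rightarrow\mathcal G+\mathcal G'+\log\kappa_\beta,\tag{1.1}$$
where $\mathcal G'$ is an independent copy of $\mathcal G$.

For real spectra, Fyodorov and Simm [FS] conjectured an explicit limit law for the GUE. Lambert and Paquette [LP] proved the leading order. Bourgade, Lopatto and Zeitouni [BLZ] proved the leading order for β-ensembles and Wigner matrices, and posed convergence in law in their Problem 1. Augeri and Zeitouni [AZ] obtained $m_N+o(\log\log N)$ for a class of Jacobi matrices containing GβE, away from $0$ and the edges. To our knowledge tightness was open even for the GUE.

### New results

**Theorem 1.** *In each of the models above, for every nondegenerate compact interval $J\subset(A,B)$ and every continuous $f$ on $J$,*
$$\gamma\Big(\max_J(X_N+f)-m_N\Big)\Rightarrow\mathcal G+\log\Big(2\pi\kappa_\beta\int_Je^{\gamma(f+\bar X)(x)+R(x,x)}\rho(x)^2\,M(dx)\Big).$$

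**Theorem 2.** *For GβE put $\bar X_N(x)=\frac14(\frac2\beta-1)\log(4-x^2+N^{-2/3})$. Then*
$$\gamma\Big(\max_{[-2,2]}(X_N-\bar X_N)-m_N\Big)\Rightarrow-y,$$
*where, with $\mathsf G$ the Barnes function,*
$$\mathbb E e^{sy}=\frac{144}{\mathsf G(7/2)^2}\Big(\frac4{\kappa_\beta}\Big)^s\,\frac{\Gamma(s+1)\Gamma(s+3)\,\mathsf G(s+7/2)^2}{\mathsf G(s+1)\,\mathsf G(s+6)},\qquad s\ge0.\tag{1.2}$$
*For $\beta=2$ the same holds with $\mathbb EX_N(x)$ in place of $\bar X_N(x)$.*

Formula (1.2) is the Fyodorov–Simm law. Their derivation leaves a factor $K^s$ undetermined, and they propose $K=2\pi$ from numerics. We obtain $K=4/\kappa_2$, but we do not compute $\kappa_2$. We also do not treat two-valued Wigner entries, or the edges of models other than GβE.

### Method

A log-gas screens external charges, so the law of its potential, modulo constants, should not depend on boundary conditions (compare [Jan]). Theorem 4 proves this in the uniform norm on macroscopic intervals. Talagrand's inequality matches two gases near two cut points, and a smooth transport then matches everything in between. This transfers the extremes of CβE to the line.

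The use of convexity goes back to [BEY, EHL], and the use of transport to [Sh14, BFG]. The matching of kernels in Section 4 is inspired by [JSW].

Below, "whp" means with probability $1-o(1)$. We write $x\lesssim y$ if $|x|\le(\log N)^Cy$ for a constant $C$. For a signed measure $\sigma$, let $[\sigma]$ be the supremum of $|\sigma(I)|$ over intervals $I$.

## 2. Results used from the literature

For CβE, $\nu_N$ and $X_N$ are defined using the uniform measure on the circle.

**(I1) Linear statistics.** For smooth compactly supported $u$, $\langle u,\nu_N\rangle$ converges in law to a Gaussian variable. For β-ensembles and CβE its Laplace transform converges [Joh88, Joh98, Sh13, BLS]. For Wigner matrices its first two moments are bounded [BWZ, LS].

By the uniform boundedness principle, $\mathbb E|\langle u,\nu_N\rangle|\le C\|u\|_{C^k}$ for some $k$ and all $u$ supported in a fixed compact set. Hence $\nu_N$, smoothly cut off outside $[A-1,B+1]$, converges in law in a negative Sobolev space. Continuity in $\nu$ refers to this space.

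**(I2) Rigidity.** For CβE and β-ensembles, whp $[\nu_N]\lesssim1$. For β-ensembles, whp all points lie in $[A-1,B+1]$. See [CMN] and [BMP, Corollaries 1.5, 1.6].

**(I3) Critical chaos** [JSW, Pow, Lac]. Let $Y$ be a centred Gaussian field with covariance $-2\log|x-y|$ plus a smooth function. For $\alpha<2$ let $M^\alpha$ be the chaos of $\frac\alpha2Y$, whose mean is Lebesgue measure. Then $(2-\alpha)^{-1}M^\alpha$ converges in probability, as $\alpha\uparrow2$, to the critical chaos $M$. This measure is locally finite, has no atoms and has full support.

For mollifications $Y_\varepsilon$, the measures $\sqrt{\log(1/\varepsilon)}\,e^{Y_\varepsilon-\mathbb EY_\varepsilon^2/2}dx$ converge to a universal multiple of $M$. The limit law is unchanged if one mollifies in another smooth coordinate [JS, Theorem 1.1].

Write $M_{\mathbb T}$ for the critical chaos on $\mathbb R/\mathbb Z$ with covariance $-2\log|e^{2\pi is}-e^{2\pi it}|$. Its total mass has the law of $e^{\mathcal G}$ [Rem].

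We need the circular result in the following form.

**Proposition 3.** *For CβE, let $f:\mathbb R/\mathbb Z\to[-\infty,\infty)$ be such that $e^f$ is continuous. Then*
$$\mathbb P\big(\max(X_N+f)\le m_N\big)\to\mathbb E\exp\Big(-\kappa_\beta\int e^{\gamma f}dM_{\mathbb T}\Big).$$

*Proof.* We recall the Poisson approximation of [PZ, §1.3]. The characteristic polynomial of size $n+1$ is $P_n^*-\alpha zP_n$. Here $P_n$ is a Szegő polynomial, and $\alpha$, the determinant up to sign, is uniform and independent of $P_n$. Cut the circle into arcs of length $2\pi k/n$. Mark each arc by the centred maximum $\widehat W$ of $2\log|P_n^*|$ on it, and by the rescaled restriction of $(P_n^*)^2$ to it. The largest $\widehat W$ is tight.

For each $L$, the marked arcs with $|\widehat W|\le L$ can be matched with the corresponding points of a Poisson process of random intensity $\mathscr D\otimes p_k$. The matching error tends to zero in probability as $n\to\infty$ and then $k\to\infty$. The measure $p_k$ is deterministic, and by [LNPZ] $\mathscr D$ is a constant multiple of $M_{\mathbb T}$. Given $\alpha$, the maximum of $e^{X_N-m_N}$ on an arc is, up to $o(1)$, a uniformly continuous function of the mark, bounded by $2e^{\widehat W/2}$.

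Let $\Lambda_{k,L}(x)$ be the $p_k$-mass of the marks with $|\widehat W|\le L$ for which this function exceeds $e^x$. Suppose $f$ is a step function, equal to $f_i$ on the arc $J_i$. For every $\epsilon>0$, as $n,k,L\to\infty$ in this order, $\mathbb P(\max(X_N+f)\le m_N\mid\alpha)$ lies asymptotically between the two numbers
$$\mathbb E\exp\Big(-\sum_i\Lambda_{k,L}(-f_i\pm\epsilon)\,\mathscr D(J_i)\Big).$$
For constant $f$ the probability does not depend on $\alpha$, by rotation invariance, so its limit is given by (1.1). The Laplace transform of the total mass of $\mathscr D$ is strictly decreasing. This forces $\Lambda_{k,L}(x)\mathscr D\to\kappa_\beta e^{-\gamma x}M_{\mathbb T}$. The claim follows for step functions, and then for general $f$ by monotonicity. ∎

## 3. The screening theorem

Let $W$ be a compact interval and $K$ a smooth symmetric function on $W^2$. Assume that
$$\iint\big(-\log|x-y|+K(x,y)\big)q(x)q(y)\,dx\,dy>0\tag{3.1}$$
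for all nonzero $q\in L^{3/2}(W)$ with $\int q=0$. Write $K(\nu,\nu)=\iint K\,d\nu\,d\nu$.

A **$K$-gas** consists, for each $N$, of a finite random set $\{x_i\}\subset W$, a σ-field $\mathcal E$ that determines its cardinality, and an $\mathcal E$-measurable function $u$, smooth inside $W$. With $\nu=\sum\delta_{x_i}-N1_Wdx$, we require two properties.

* **(G1)** Given $\mathcal E$, the points have density proportional to $e^{-\beta H}$, where
$$H=-\sum_{i<j}\log|x_i-x_j|+N\sum_i\int_W\log|x_i-y|\,dy+\tfrac12K(\nu,\nu)+\sum_iu(x_i).$$
* **(G2)** For each $k$ and each compact $J\subset\operatorname{int}W$, whp $[\nu]\lesssim1$ and $\|u\|_{C^k(J)}\lesssim1$.

The **potential** of the gas is
$$\Phi(x)=\int\big(\log|x-y|-K(x,y)\big)d\nu(y)-u(x).$$

**Theorem 4.** *Consider two $K$-gases, labelled $0$ and $1$, with the same $\beta$ and $K$. Let $J\subset\operatorname{int}W$ be a compact interval. The gases can be coupled so that whp there are a random constant $c$ and a random diffeomorphism $T$ between intervals containing $J$ such that:*

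1. *$T$ maps the points of gas $0$ in its domain onto the points of gas $1$ in its range;*
2. *$\|T-\mathrm{id}\|_{C^1}\le N^{-1/2}$;*
3. *$\Phi^1\circ T=\Phi^0+c+o(1)$ uniformly on $J$.*

*Proof.* After an affine change of variable, $W=[0,1]$ and the density $N$ becomes a number $n\asymp N$. This changes $\Phi$ by a constant. Fix $\delta>0$ with $J\subset(4\delta,1-4\delta)$, and label the points increasingly.

Call a configuration *regular* if the bounds in (G2) hold with a fixed large power of $\log n$. Then $x_j-j/n\lesssim1/n$. For $\sigma$ of mass zero on $[0,1]$, integration by parts gives
$$\Big|\int\varphi\,d\sigma\Big|\le[\sigma]\,\|\varphi'\|_1,\qquad|\Psi(\sigma,\sigma)|\le[\sigma]^2\|\partial_1\partial_2\Psi\|_\infty.\tag{3.2}$$

**Conditional laws.** Take indices $a<b$ with $a/n$ and $1-b/n$ in $[\delta/2,3\delta]$. The *exterior data* are $\mathcal E$ and the points $x_j$ with $j\notin(a,b)$. Let $I=(x_a,x_b)$ and $m=b-a-1$, and let $\mathsf A:(0,1)\to I$ be the increasing affine bijection. Put
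$$t_j=\mathsf A^{-1}x_j,\qquad\sigma=\sum_{a<i<b}\delta_{t_i}-m\,dt,\qquad U(t)=\int_0^1\log|t-y|\,dy.$$
The measure $\nu^\circ=\nu-\mathsf A_*\sigma$ depends only on the exterior data. Let $\Phi^\circ$ be the potential computed with $\nu^\circ$, and set $g=-\Phi^\circ\circ\mathsf A$ and $K_{\mathsf A}=K(\mathsf A\cdot,\mathsf A\cdot)$. Expanding (G1), the conditional Hamiltonian of the interior points is, up to a constant,
$$H=H_*+\tfrac12K_{\mathsf A}(\sigma,\sigma)+\sum g(t_i),\qquad H_*=-\sum_{i<j}\log|t_i-t_j|+m\sum U(t_i).\tag{3.3}$$
Moreover,
$$\Phi(\mathsf At)=\int\big(\log|t-y|-K_{\mathsf A}(t,y)\big)d\sigma(y)-g(t).\tag{3.4}$$

Call the exterior data regular if $\nu^\circ$ and $u$ satisfy the bounds of (G2). This holds whp. In that case $\nu^\circ$ has constant density $\lesssim1$ on $I$. Integrating by parts outside $I$ gives
$$g^{(k)}(t)\lesssim d(t)^{-k}\quad(k\ge1),\qquad d(t)=\min(t,1-t).\tag{3.5}$$

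**Step 1: small gaps are rare.** We claim that, for $\eta\in(0,1)$, the expected number of points of $[\delta/2,1-\delta/2]$ within $\eta/n$ of another point, counted on regular configurations, is $\lesssim\eta n$.

Choose a point uniformly, and condition on $\mathcal E$ and on the others, which we may assume regular. On any interval of length $1/n$ in this range, the chosen point has density proportional to $|P|^\beta e^{\phi}$. Here $P$ is the polynomial vanishing at the other points within $1/n$ of the interval, so $\deg P\lesssim1$. Integration by parts gives $\phi'\lesssim n$.

Use cells of length $n^{-1}(\log n)^{-C}$, on which $\phi$ varies by at most 1. By Markov's inequality for polynomials, $|P|$ exceeds half its maximum over a cell on a fraction at least $c(1+\deg P)^{-2}$ of that cell. So the density conditioned on a cell is $\lesssim n$. The conditional probability of falling within $\eta/n$ of another point is therefore $\lesssim\eta$, which proves the claim.

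In particular, whp all gaps in this range exceed $n^{-3}$.

**Step 2: matching near two cut points.** Apply (3.3) with $a_0=\lfloor\delta n\rfloor$ and $b_0=\lfloor(1-\delta)n\rfloor$. Let $\mathcal C$ be the convex set where $|t_i-(i-a_0)/m|\le(\log n)^C/n$ and all gaps, including the two boundary gaps, are at least $n^{-3}$. Let $P_*$ be the probability measure proportional to $1_{\mathcal C}e^{-\beta H_*}$. It is the same for both gases. Since $U''\ge4$, on $\mathcal C$ we have
$$\nabla^2H_*(v,v)\ge Q(v):=|v|^2+\frac{n^2}{(\log n)^{C'}}\sum_{i<j}\frac{(v_i-v_j)^2}{(i-j)^2}.$$

For regular exterior data, (3.2) and (3.5) show that $H-H_*$ has oscillation $\lesssim1$ on $\mathcal C$. Condition either gas on the event that the exterior data are regular and $t\in\mathcal C$. This event has probability $1-o(1)$. The resulting law $P$ of $t$ has relative entropy $\operatorname{Ent}(P|P_*)\lesssim1$.

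Talagrand's inequality for uniformly log-concave measures [BL] gives a coupling of $P$ and $P_*$ with $\beta\,\mathbb EQ(t-t^*)\le2\operatorname{Ent}(P|P_*)$. Glue these couplings for the two gases along $P_*$. The two lengths $x_{b_0}-x_{a_0}$ differ by $\lesssim1/n$. Hence $z_j=x_j^1-x_j^0$ satisfies
$$\mathbb E\sum_{a_0<i<j<b_0}\frac{(z_i-z_j)^2}{(i-j)^2}\lesssim n^{-2}.$$

We now choose new indices by averaging this bound, together with Step 1 for $\eta=n^{-1/4}$. There is a deterministic $a\in[2\delta n,3\delta n]$ such that $\mathbb E\sum_{j\ne a}(z_j-z_a)^2/(j-a)^2\lesssim n^{-3}$, and such that whp $x_{a+1}-x_a\ge n^{-5/4}$ in both gases. Choose $b\in[(1-3\delta)n,(1-2\delta)n]$ in the same way.

From now on (3.3)–(3.5) refer to these $a,b$. The lengths $|I^0|,|I^1|$ differ by $\lesssim1/n$, so whp
$$\sum_{a_0<j<a}\frac{(t_j^1-t_j^0)^2}{(a-j)^2}+\sum_{b<j<b_0}\frac{(t_j^1-t_j^0)^2}{(j-b)^2}\lesssim n^{-3}.\tag{3.6}$$
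Extend the coupling to the unconditioned laws, and keep only the exterior data. Define
$$\mathcal R=\big\{[\sigma]\le(\log n)^C,\ \min_{a<i<b}d(t_i)\ge n^{-5/4}\big\}.$$
Whp the exterior data are regular, satisfy (3.6), and give $\mathcal R$ conditional probability $1-o(1)$ in both gases. Fix such data. It remains to couple the two conditional laws.

**Step 3: the difference of the external fields.** Let $D=g^1-g^0$. For $t\le1/2$, the part of $\nu^\circ$ on $[x_{a_0+1},x_a]$ contributes
$$-\sum_{a_0<j\le a}\frac1{t-t_j}+n|I|\log\frac{t-t_{a_0+1}}t$$
to $g'(t)$. Everything else contributes $\lesssim|\log t|$. Therefore
$$D'(t)\lesssim|\log t|+\sum_{a_0<j<a}\frac{|t_j^1-t_j^0|}{(t-t_j^0)(t-t_j^1)}.$$

Let $\ell=n^{-c_0}$, with $c_0>0$ small and fixed below. Integrate over $[n^{-5/4},\ell]$ and write $k=a-j$. By (3.6), the terms with $k\le(\log n)^C$ contribute $\lesssim n^{-3/2}n^{5/4}$. For the other terms $|t_j^0|,|t^1_j|\ge k/(2n)$. By Cauchy–Schwarz and (3.6) they contribute
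$$\lesssim\sum_j|t_j^1-t_j^0|\min\Big(\frac nk,\frac{\ell n^2}{k^2}\Big)\lesssim n^{-3/2}\Big(\sum_k\min\big(n^2,\ell^2n^4k^{-2}\big)\Big)^{1/2}\lesssim\ell^{1/2}.$$

The same holds near $1$. Cut off $D'$ smoothly where $d\le\ell$. This gives a decomposition $D=D_1+D_2$, with $D_2$ constant on $\{d\ge\ell\}$, and
$$\|D_1'\|_1\lesssim1,\qquad\|D_1^{(k)}\|_\infty\lesssim\ell^{-k}\ \ (k\ge1),\qquad\int_{d\ge n^{-5/4}}|D_2'|\lesssim\ell^{1/2}.\tag{3.7}$$

**Step 4: the vector field.** Let $K_*$ be $K$ rescaled from $[a/n,b/n]$ to $[0,1]$. In both gases $\|K_{\mathsf A}-K_*\|_{C^2}\lesssim1/n$. Define
$$\mathcal L\psi(t)=\int_0^1\big(-\log|t-y|+K_*(t,y)\big)\psi'(y)\,dy.$$
With $r=n^{-1/20}$, we construct a smooth $\psi$ supported in $[r,1-r]$ such that
$$\|\psi\|_\infty\lesssim1,\qquad\|\psi\|_{C^3}\lesssim r^{-3},\qquad\|(\mathcal L\psi-D_1)'\|_1\lesssim r^{1/4}.\tag{3.8}$$

Write $t=(1-\cos\theta)/2$. Let $\mathcal H$ be the Hilbert space of functions $\varphi=\sum_{k\ge1}\varphi_k\cos k\theta$, modulo constants, with squared norm $\sum k\varphi_k^2$. Put $S\varphi=\pi^{-1}\sum\varphi_k\sin k\theta$. The expansion
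$$-\log|t-t'|=\log4+\sum_{k\ge1}\frac2k\cos k\theta\cos k\theta'$$
gives $\mathcal LS=1+\mathcal B$ modulo constants, where $\mathcal B\varphi=-\int\partial_2K_*(\cdot,y)S\varphi(y)\,dy$.

The operator $\mathcal B$ maps $\mathcal H$ boundedly into every $C^k$, so it is compact on $\mathcal H$. If $(1+\mathcal B)\varphi=0$, then $\varphi$ is smooth, and $q=(S\varphi)'\in L^{3/2}$ has mass zero and energy zero. By (3.1), $\varphi=0$. Hence $1+\mathcal B$ is invertible. Its inverse is bounded uniformly in $n$, because $\mathcal B$ depends continuously on $(a/n,b/n)$, which lies in a compact set.

By (3.7), the cosine coefficients of $D_1$ are $\lesssim\min(k^{-1},\ell^{-2}k^{-2})$. So their absolute sum and $\|D_1\|_{\mathcal H}$ are $\lesssim1$. Let $\varphi=(1+\mathcal B)^{-1}D_1$, so that $\varphi=D_1-\mathcal B\varphi$. Then $\|S\varphi\|_\infty\lesssim1$. The functions $\sin k\theta/\sin\theta$ are polynomials in $t$ whose $C^3$ norms are $O(k^7)$. Hence
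$$S\varphi=\sqrt{t(1-t)}\,p(t),\qquad\|p\|_{C^3}\lesssim\ell^{-10}.$$
Fix $c_0=1/800$, so that $\ell^{-10}=r^{-1/4}$. Let $\psi$ be $S\varphi$ times a standard cutoff that vanishes for $d\le r$ and equals 1 for $d\ge2r$. The first two bounds in (3.8) follow.

For the third, let $\psi_0$ be the piece discarded near $0$. The function $y\mapsto\psi_0(ry)$ is supported in $[0,2]$. Its derivative has mean zero and $L^{3/2}$ norm $\lesssim r^{1/2}\ell^{-10}=r^{1/4}$. The Hilbert transform of this derivative has $L^1(\mathbb R)$ norm $\lesssim r^{1/4}$: use M. Riesz's theorem on $[-4,4]$, and the decay $y^{-2}$ outside. By scale invariance, $\int\log|\cdot-y|\psi_0'(y)dy$ has total variation $\lesssim r^{1/4}$. The $K_*$ term is bounded by $C\|\psi_0\|_1$. The piece near $1$ is identical, and (3.8) is proved.

**Step 5: the transport.** Move every point of $[0,1]$ by $\dot t=\psi(t)/m$ for times $s\in[0,1]$, and let $T_1$ be the time-one map. Let $\mathcal R^+$ be $\mathcal R$ with the bound on $[\sigma]$ increased by $2\|\psi\|_\infty$. Then $T_1\mathcal R^+\supset\mathcal R$, and $[\sigma]\lesssim1$ along trajectories started in $\mathcal R^+$.

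Define $H_s$ and $\Phi_s$ by the right sides of (3.3) and (3.4), with kernel $K_*$ and field $g_s=g^0+sD_1$. Put $\Psi(t,y)=\frac{\psi(t)-\psi(y)}{t-y}$. Along the flow,
$$\begin{aligned}\frac{dH_s}{ds}={}&\sum_iD_1(t_i)-\frac1{2m}\sum_{i\ne j}\Psi(t_i,t_j)+\sum_i\psi(t_i)U'(t_i)\\&+\frac1m\sum_i\psi(t_i)\Big(\int\partial_1K_*(t_i,y)\,d\sigma(y)+g_s'(t_i)\Big).\end{aligned}$$
Substitute $\sum\delta_{t_i}=m\,dt+\sigma$, and use the identity
$$\int_0^1\Psi(t,y)\,dy=\psi(t)U'(t)-\int_0^1\log|t-y|\,\psi'(y)\,dy.\tag{3.9}$$
The leading terms linear in $\sigma$ add up to $\int(D_1-\mathcal L\psi)\,d\sigma$, which is $\lesssim r^{1/4}$. Every other term either does not depend on the configuration or carries a factor $1/m$. By (3.2), (3.5) and (3.8), the terms of the second kind are $\lesssim n^{-1}r^{-5}$. The logarithm of the Jacobian has derivative $m^{-1}\int\psi'd\sigma=o(1)$.

By (3.7), $\sum D_2(t_i)$ is constant up to $o(1)$ on $T_1\mathcal R^+$. Replacing $K_*$ by $K_{\mathsf A}$ also costs $o(1)$. Thus the two conditional densities satisfy, for some constant $Z$ and uniformly on $\mathcal R^+$,
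$$p^1(T_1t)\operatorname{Jac}T_1(t)=Z\,p^0(t)(1+o(1)).$$
The sets $\mathcal R^+$ and $T_1\mathcal R^+$ have probability $1-o(1)$ under $p^0$ and $p^1$ respectively. Integrating gives $Z=1+o(1)$. So the image of $p^0$ under $T_1$ is within $o(1)$ of $p^1$ in total variation, and we can couple the interiors so that whp $t_i^1=T_1t_i^0$ for all $a<i<b$.

Finally, let a test point $x$, at distance of order one from $\{0,1\}$, move with the same flow. By (3.9),
$$\begin{aligned}\frac d{ds}\Phi_s(x)&=\frac1m\sum_i\big(\Psi(x,t_i)-\partial_2K_*(x,t_i)\psi(t_i)\big)-\psi(x)U'(x)-D_1(x)+o(1)\\&=\mathcal L\psi(x)-D_1(x)+o(1).\end{aligned}$$
By (3.8) this is constant in $x$ up to $o(1)$. The theorem follows with $T=\mathsf A^1\circ T_1\circ(\mathsf A^0)^{-1}$. ∎

## 4. Proof of Theorem 1 for β-ensembles

Let $\zeta:(0,1)\to(A,B)$ be the inverse of the distribution function of $\rho$. For CβE let $\zeta(s)=e^{2\pi is}$. We use $\zeta$ to regard $X_N$ as a function on $(0,1)$. In this coordinate the equilibrium density is 1.

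### The quantity to be transferred

Fix a smooth compactly supported mollifier $\theta$, and set
$$\mathcal M_\varepsilon(Y)(ds)=c_\theta\,\varepsilon\sqrt{\log(1/\varepsilon)}\;e^{\gamma(Y*\theta_\varepsilon)(s)}ds.$$
Suppose $Y$ is Gaussian, with continuous mean $\bar Y$ and covariance $\beta^{-1}(-\log|s-t|+R_Y(s,t))$, where $R_Y$ is smooth. By (I3) we can choose the constant $c_\theta$, independently of $Y$, so that $\mathcal M_\varepsilon(Y)$ converges to $2\pi\kappa_\beta e^{\gamma\bar Y+R_Y(s,s)}$ times the critical chaos of $\gamma(Y-\bar Y)$.

On the circle $R_Y(s,s)=-\log2\pi$, so the limit is $\kappa_\beta M_{\mathbb T}$. On the line $R_Y(s,s)=R(x,x)+\log\rho(x)$ and $ds=\rho\,dx$. So the limit has the law of
$$2\pi\kappa_\beta\,e^{\gamma\bar X(x)+R(x,x)}\rho(x)^2M(dx).\tag{4.1}$$

Call $f:(0,1)\to[-\infty,\infty)$ a *profile* if $e^f$ is continuous, nonzero and compactly supported. Fix a profile $f$, a compact interval $W\subset(0,1)$ whose interior contains $\operatorname{supp}e^f$, and a smooth $F$ with $F'$ compactly supported. Define
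$$\Delta(Y)=F\big(\gamma(\sup(Y+f)-m_N)\big)-\mathbb E_{\mathcal G}F\Big(\mathcal G+\log\int e^{\gamma f}d\mathcal M_\varepsilon(Y)\Big).$$
This functional is bounded, and Lipschitz for the uniform norm on $W$, uniformly in $N$ and small $\varepsilon$. Write $a_{N,\varepsilon}\approx0$ if $\lim_{\varepsilon\to0}\limsup_{N\to\infty}|a_{N,\varepsilon}|=0$.

It suffices to prove
$$\mathbb E\Delta(X_N)\approx0.\tag{4.2}$$
Indeed, (I1) and (4.1) then give Theorem 1 for profiles. The statement for an interval $J$ follows by monotonicity, since $M$ has no atoms.

### Three lemmas

**Lemma 5.** *Let $J$ be a compact interval whose interior contains $\operatorname{supp}e^f$. Suppose that whp $Y^1\circ T=Y^0+o(1)$ uniformly on $J$, with $\|T-\mathrm{id}\|_{C^1}\le N^{-1/2}$ and $\|Y^0\|_{L^1(J)}\le N^{1/4}$. Suppose also that $\sup_JY^0-m_N$ is bounded above in probability. Then $\Delta(Y^1)-\Delta(Y^0)\to0$ in probability, for each small $\varepsilon$.*

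*Proof.* A change of variable shows that smooth averages of $Y^1$ and $Y^0$ differ by $o(1)$. This handles the second term of $\Delta$. Since $e^f$ is uniformly continuous, the two numbers $\sup e^fe^{Y-m_N}$ differ by $o(1)$ in probability. Finally, $F(\gamma\log\cdot)$ is uniformly continuous on $[0,\infty)$. ∎

Fix $\chi\in C_c^\infty(\operatorname{int}W)$ with $\int\chi=1$, and write $\widehat Y=Y-\int\chi Y$. For a $K$-gas, whp $\|\Phi\|_{L^1(J)}\lesssim1$, by (G2) and the $L^2$-boundedness of the Hilbert transform. The same change of variable then shows that the constant in Theorem 4 is $\int\chi\Phi^1-\int\chi\Phi^0+o(1)$. So for two $K$-gases and every $h\in C(W)$,
$$\mathbb E\Delta(\widehat{\Phi^1}+h)-\mathbb E\Delta(\widehat{\Phi^0}+h)\to0,\tag{4.3}$$
provided $\sup_J\widehat{\Phi^0}-m_N$ is bounded above in probability for every compact $J\subset\operatorname{int}W$.

**Lemma 6.** *Let $\Theta_N\Rightarrow\Theta$ in a separable Hilbert space, and let $Y_N$ be random functions. Let $\mathcal O$ be a family of continuous functions whose span is dense in $L^1$ of the law of $\Theta$, with $\Omega(\Theta_N)$ uniformly integrable for each $\Omega\in\mathcal O$. Suppose that*
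$$\mathbb E[\Omega(\Theta_N)\Delta(Y_N+h)]\approx0\qquad\text{for all }\Omega\in\mathcal O,\ h\in C(W).$$
*Then $\mathbb E[\Omega(\Theta_N)\Delta(Y_N+h(\Theta_N))]\approx0$ for every bounded continuous $\Omega$ and every continuous map $h$ into $C(W)$.*

*Proof.* Since $\Delta$ is bounded, density extends the hypothesis to all bounded continuous $\Omega$. By tightness, $\Theta_N$ lies in a fixed compact set with probability at least $1-\epsilon$. On this set take a finite partition of unity such that the map $h$ varies by at most $\epsilon$ on the support of each member. Apply the hypothesis to each member, and use that $\Delta$ is Lipschitz. ∎

Let $e_k$ be smooth functions supported in a fixed compact subset of $(0,1)$, with $\sum_k\|e_k\|_{C^j}^2<\infty$ for every $j$. Let $v$ be a smooth function on the circle, or a smooth function on the line supported in $[A-1,B+1]$. Let $\mathbb P^v$ be the law of CβE, or of the β-ensemble, reweighted by
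$$\Omega_v(\nu_N)=\exp\Big(\beta\langle v,\nu_N\rangle-\frac\beta2\sum_k\langle e_k,\nu_N\rangle^2\Big).$$
By (I1), the density of $\mathbb P^v$ is bounded in $L^2$. So events that hold whp still hold whp under $\mathbb P^v$.

**Lemma 7.** *Under $\mathbb P^v$, the points in $W$ form a $K$-gas with*
$$K=K_\zeta+\sum_ke_k\otimes e_k,\qquad K_\zeta(s,t)=-\log\Big|\frac{\zeta(s)-\zeta(t)}{s-t}\Big|,$$
$$\Phi=X_N+\Big(\frac1\beta-\frac12\Big)\log|\zeta'|+v-\sum_k\langle e_k,\nu_N\rangle e_k.$$

*Proof.* Let $\mathcal E$ be generated by the points outside $\zeta(W)$, and let $\nu_{\rm out}$ be the restriction of $\nu_N$ to that region. On $[A,B]$, the function $V/2$ equals $\int\log|\cdot-y|\rho(y)dy$ up to a constant. Changing variables in the joint density gives (G1) with
$$u=-\int\log|\zeta(\cdot)-y|\,d\nu_{\rm out}(y)+\Big(\frac12-\frac1\beta\Big)\log|\zeta'|-v+\sum_k\langle e_k,\nu_{\rm out}\rangle e_k.$$
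Here $\frac12$ comes from the diagonal of $K_\zeta$, and $\frac1\beta$ from the Jacobian. The formula for $\Phi$ follows, and (I2) gives (G2). Condition (3.1) holds because a nonzero planar measure of mass zero has positive logarithmic energy. ∎

### The circle

We claim that for CβE,
$$\mathbb E[\Omega(\nu_N)\Delta(X_N+h(\nu_N))]\approx0\tag{4.4}$$
for all bounded continuous $\Omega$ and all continuous maps $h$ into $C(W)$.

Proposition 3 gives $\mathbb E\Delta(X_N+h)\approx0$ for deterministic $h$. Take all $e_k=0$, and take $v$ of mean zero. By Lemma 7 and (4.3),
$$\mathbb E^v\Delta(\widehat{X_N+v}+h)-\mathbb E\Delta(\widehat{X_N}+h)\to0.\tag{4.5}$$
In the Gaussian limit $\beta\operatorname{Cov}(X,\langle v,\nu\rangle)=-v$. So $X_N+v$ under $\mathbb P^v$ has the same limit law as $X_N$ under $\mathbb P$. The two averages subtracted in (4.5) therefore converge in law to $\int(\chi-1)X$, a centred Gaussian variable of variance $O(\|\chi-1\|_2^2)$.

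Enlarge $W$ and let $\chi\to1$ in $L^2(0,1)$. Since $\Delta$ is Lipschitz, we get $\mathbb E^v\Delta(X_N+v+h)\approx0$. As $h$ is arbitrary, $\mathbb E[\Omega_v\Delta(X_N+h)]\approx0$ for all $v$ and $h$. Exponentials span a dense subspace of the Gaussian $L^2$ space, so Lemma 6 gives (4.4).

### From the circle to the line

The difference of the two kernels $K_\zeta$, for the line and the circle, extends from $W^2$ to a smooth symmetric function on $(\mathbb R/\mathbb Z)^2$. In a real trigonometric basis $(\phi_j)$ it equals
$$\sum_{j,k}c_{jk}\,\phi_j\otimes\phi_k=\sum_{j,k}\frac{c_{jk}}4\Big((\phi_j+\phi_k)^{\otimes2}-(\phi_j-\phi_k)^{\otimes2}\Big),$$
with rapidly decreasing coefficients. Separate the positive and negative terms, and multiply by a cutoff equal to 1 on $W$. We obtain one family $(e_k)$ for the line and one for the circle, such that the two kernels $K$ of Lemma 7 coincide on $W^2$.

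Let gas 0 be the reweighted CβE with $v=0$. Its weight is bounded and continuous, and $\widehat{\Phi^0}-X_N$ is a continuous function of $\nu_N$. By (4.4), $\mathbb E\Delta(\widehat{\Phi^0}+h)\approx0$. The upper bound required in (4.3) follows from (1.1).

Let gas 1 be the reweighted β-ensemble, with arbitrary $v$. Then whp $\widehat{\Phi^1}=X_N+h_0(\nu_N)+\widehat v$, for a continuous map $h_0$ that does not depend on $v$. By (4.3), after absorbing $\widehat v$ into $h$,
$$\mathbb E\big[\Omega_v(\nu_N)\,\Delta(X_N+h_0(\nu_N)+h)\big]\approx0\qquad\text{for all }v,h.$$
The functions $\Omega_v$ are the exponentials multiplied by one bounded, strictly positive function. Their span is therefore dense. Lemma 6 now shows that **(4.4) holds for the β-ensemble**. This contains (4.2). ∎

## 5. Proof of Theorem 2

### The edges

Put $v=2/\beta$. Take independent variables $b_k\sim\mathcal N(0,v)$ and $a_k^2\sim\chi^2_{\beta k}/\beta$. Let $\mathsf J_k$ be the symmetric tridiagonal matrix with diagonal $b_1,\dots,b_k$ and off-diagonal $a_1,\dots,a_{k-1}$. The spectrum of $\mathsf J_k/\sqrt k$ is GβE of size $k$ [DE]. This couples all the fields $X_k$.

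The next lemma shows that a high value near the edge at size $N$ produces a high value in the bulk at size about $2N$.

**Lemma 8.** *There are $c,C>0$ such that, for large $N$ and all $x\in[3/2,2]$,*
$$\mathbb P\Big(\max_{k\in\{2N-1,2N\}}X_k\big(x\sqrt{N/k}\big)\ge X_N(x)-\bar X_N(x)-C\ \Big|\ \mathsf J_N\Big)\ge c.$$

*Proof.* All estimates are conditional on $\mathsf J_N$, and uniform in $\mathsf J_N$ and $x$. Sums run over $N\le k<2N$, and $\mathbb E_k$ denotes expectation given $\mathsf J_k$.

Let $E=x\sqrt N$ and $q_k=\det(E-\mathsf J_k)$, so that $q_{k+1}=(E-b_{k+1})q_k-a_k^2q_{k-1}$. With $\ell=N^{1/3}$, set
$$s_k=\sqrt{k+\ell-E^2/4},\qquad z_k=\frac E2+is_k,\qquad w_k=q_k-\bar z_kq_{k-1},$$
and put $\vartheta_k=\bar z_k/z_k$ and $\omega_k=\bar w_k/w_k$. Then $|z_k|^2=k+\ell$, $q_k=\operatorname{Im}(z_kw_k)/s_k$ and $q_{k-1}=\operatorname{Im}w_k/s_k$. The recursion becomes $w_{k+1}=z_kw_k(1+\xi_k)$, where
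$$\xi_k=\frac{(z_{k+1}-z_k-b_{k+1})(1-\vartheta_k\omega_k)+(k+\ell-a_k^2)(1-\omega_k)/z_k}{2is_k}.$$
We have $s_k\ge N^{1/6}$, $\mathbb E_k|\xi_k|^p\le C_ps_k^{-p}$, and
$$\mathbb E_k\xi_k=\frac{s_{k+1}-s_k}{2s_k}(1-\vartheta_k\omega_k)+\frac{\ell(1-\omega_k)}{2is_kz_k}=O\big(N^{-1/6}s_k^{-1}\big),\tag{5.1}$$
$$\mathbb E_k\xi_k^2=-\frac v{4s_k^2}\Big((1-\vartheta_k\omega_k)^2+\vartheta_k(1-\omega_k)^2\Big)+O\big(N^{-1/3}s_k^{-2}\big).\tag{5.2}$$

*Oscillating sums.* Let $j\in\{1,2\}$. Let $c_k$ be deterministic, with $|c_k|\le CN^{-1/6}s_k^{-1}$ and $|c_{k+1}-c_k|\le CN^{-1/6}s_k^{-3}$. We claim that $\sum c_k\omega_k^j$ is bounded in $L^2$.

Since $x\ge3/2$, $\arg z_k$ stays away from $\pi/2$, and so $|\vartheta_k^j-1|\asymp s_k/\sqrt N$. Hence $y_k=c_k/(\vartheta_k^j-1)$ satisfies $|y_k|\le C\ell s_k^{-2}$ and $|y_{k+1}-y_k|\le C\ell s_k^{-4}$. Write $\omega_{k+1}^j=\vartheta_k^j\omega_k^j(1+\eta_k)$. Then $|\mathbb E_k\eta_k|\le CN^{-1/6}s_k^{-1}$, $\mathbb E_k|\eta_k|^2\le Cs_k^{-2}$, and
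$$c_k\omega_k^j=y_k(\omega_{k+1}^j-\omega_k^j)-y_k\vartheta_k^j\omega_k^j\eta_k.$$
The first terms have bounded sum, by summation by parts. The second terms have total drift at most $CN^{1/6}\sum s_k^{-3}=O(1)$, and martingale variance at most $C\ell^2\sum s_k^{-6}=O(1)$. This proves the claim.

*Growth of $w_k$.* Since $\sum s_k^{-3}\to0$,
$$\sum\log|1+\xi_k|=\operatorname{Re}\sum\big(\xi_k-\tfrac12\mathbb E_k\xi_k^2\big)+o_{\mathbb P}(1).$$
The claim applies to every term of (5.1) and (5.2) that contains $\omega_k$. The other terms contribute
$$\frac{1+v}{4s_k^2}-\frac\ell{2(k+\ell)}+O\big(N^{-1}+s_k^{-4}\big)$$
at step $k$. The middle term cancels $\log|z_k|-\frac12\log k$, up to $O(N^{-1})$. Put $L=\sum s_k^{-2}=\log(N/s_N^2)+O(1)$ and $\mathcal N=\sum\operatorname{Re}(\xi_k-\mathbb E_k\xi_k)$. We obtain
$$\log\frac{|w_{2N}|}{\sqrt{(2N)!}}=\log\frac{|w_N|}{\sqrt{N!}}+\frac{1+v}4L+\mathcal N+O_{\mathbb P}(1).\tag{5.3}$$

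The variable $b_{k+1}$ alone contributes conditional variance $v(1-\operatorname{Re}\vartheta_k^2\omega_k^2)/(8s_k^2)$ to $\mathcal N$. By the claim, $\mathbb E\mathcal N^2\ge vL/8-C$. Burkholder's inequality gives $\mathbb E\mathcal N^4\le CL^2$. For large $L$ we use the bound $\mathbb P(\mathcal N\ge0)\ge(\mathbb E\mathcal N^2)^2/(4\mathbb E\mathcal N^4)$, valid for centred variables. For bounded $L$ we use Chebyshev's inequality. In both cases $\mathbb P(\mathcal N\ge-C)\ge c$.

*Conclusion.* By Stirling's formula, for $N\le k\le2N$,
$$X_k(E/\sqrt k)=\log\frac{|q_k|}{\sqrt{k!}}-\frac{E^2}4+\frac14\log N+O(1).$$
Also $\log|w_N|\ge\log|q_N|-L/2-C$ and $|w_{2N}|\le|q_{2N}|+C\sqrt N|q_{2N-1}|$. Finally, $\frac{v-1}4L=-\bar X_N(x)+O(1)$. Inserting these facts into (5.3) proves the lemma. ∎

Apply Lemma 8 at a $\mathsf J_N$-measurable maximiser of $X_N-\bar X_N$ on $[2-\delta,2]$. For every fixed $t$,
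$$\mathbb P\Big(\max_{[2-\delta,2]}(X_N-\bar X_N)\ge m_N-t\Big)\le\frac1c\sum_{k=2N-1}^{2N}\mathbb P\Big(\max_{|x-\sqrt2|\le\delta}X_k\ge m_N-t-C\Big).$$
By Theorem 1, the right side tends to $0$ as $N\to\infty$ and then $\delta\to0$, because $M$ has no atom at $\sqrt2$. The left edge is symmetric. In the bulk, $\bar X_N\to\bar X$ locally uniformly. Hence
$$\gamma\Big(\max_{[-2,2]}(X_N-\bar X_N)-m_N\Big)\Rightarrow\mathcal G+\log Z,\qquad Z=\frac{\kappa_\beta}{2\pi}\int_{-2}^2(4-x^2)\,M(dx).$$

### The law of Z

Let $M_1^\alpha$ and $M_1$ be the subcritical and critical chaos on $[0,1]$ for the covariance $-2\log|t-t'|$. Remy and Zhu [RZ, Theorem 1.1] compute the moments of $\int t(1-t)\,dM_1^\alpha$. Their formula gives, for every $s\ge0$,
$$\lim_{\alpha\uparrow2}\mathbb E\Big(\frac1{2-\alpha}\int t(1-t)\,dM_1^\alpha\Big)^{-s}=\frac{\mathsf G(6+2s)}{\mathsf G(1+s)\,\mathsf G(3+s)^2\,\mathsf G(6+s)}.$$
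By (I3) and uniform integrability, this is $\mathbb EZ_1^{-s}$, where $Z_1=\int t(1-t)\,dM_1$. The variable $Z_1$ is finite, since the field extends to a larger interval.

In the variable $t=(x+2)/4$, the covariance of $\gamma X$ is $-2\log|t-t'|-4\log2$. Therefore, for an independent $g\sim\mathcal N(0,4\log2)$,
$$Z\,e^{g-2\log2}\overset{d}=\frac{32\kappa_\beta}\pi Z_1,\qquad\text{so}\qquad\mathbb EZ^{-s}=2^{-2s^2-2s}\Big(\frac\pi{32\kappa_\beta}\Big)^s\,\mathbb EZ_1^{-s}.$$
Use the duplication formula
$$\mathsf G(2z)=\text{const}\cdot2^{2z^2}(8\pi)^{-z}\,\mathsf G(z)\,\mathsf G(z+\tfrac12)^2\,\mathsf G(z+1)$$
at $z=s+3$, and multiply by $\mathbb Ee^{-s\mathcal G}=\Gamma(1+s)$. This gives (1.2). The prefactor is fixed by taking $s=0$.

### Centring by the expectation when β = 2

It suffices to show that $\mathbb EX_N\to0$ locally uniformly in $(-2,2)$, and that $\mathbb EX_N\ge-C$ on $[-2,2]$.

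Let $\mathsf s$ and $\mathsf m$ be the empirical and limiting Stieltjes transforms at $z=x+i\eta$. The GUE loop equation reads $(2\mathsf m+z)\mathbb E(\mathsf s-\mathsf m)=-\mathbb E(\mathsf s-\mathsf m)^2$. By [BMP, Remark 1.3], $\mathbb E|\mathsf s-\mathsf m|^2\le C(N\eta)^{-2}$ for $|x|\le2$ and $\eta\le\eta_0$. Hence
$$|\partial_\eta\mathbb EX_N(x+i\eta)|\le\frac C{N\eta^2|z^2-4|^{1/2}}.$$
At height $\eta_0$ the mean tends to $0$ uniformly, by (I1). Put $d=4-x^2+N^{-2/3}$ and $\eta=t/(N\sqrt d)$, with $t\ge1$ fixed. Integrating gives $|\mathbb EX_N(x+i\eta)|\le C/t+o(1)$.

With $\rho_N$ the mean spectral density,
$$\mathbb EX_N(x+i\eta)-\mathbb EX_N(x)=\frac N2\int\log\Big(1+\frac{\eta^2}{(x-u)^2}\Big)(\rho_N-\rho)(u)\,du.$$
By the Plancherel–Rotach asymptotics, $\rho_N\to\rho$ locally uniformly in the bulk, and $\rho_N(u)\le C(\sqrt d+|x-u|^{1/2})$ for all $u$. So the right side is $o(1)$ in the bulk. For $t=1$ it is at most $C(N\eta\sqrt d+N\eta^{3/2})=O(1)$ on all of $[-2,2]$. Both claims follow. ∎

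## 6. Proof of Theorem 1 for Wigner matrices

We compare with the GOE or GUE, for which (4.4) is now known, following the general scheme of [LLM, BLZ]. Fix a small $\delta>0$, and let $\bar\lambda_k$ be the semicircle quantiles. We use rigidity [EYY1]: with probability $1-O(N^{-C})$ for every $C$,
$$|\lambda_k-\bar\lambda_k|\le N^{\delta-2/3}\min(k,N+1-k)^{-1/3}\quad\text{for all }k.$$

**Regularisation.** Let $\eta=N^{-1-\delta}$ and $X^\eta_N(x)=X_N(x+i\eta)$. Then $X_N\le X_N^\eta+O(N\eta)$ and $\|X_N^\eta-X_N\|_1=O(N\eta)$. Conversely, $X_N^\eta$ is the Poisson integral of $X_N$, and whp $\sup X_N\le N^{1/4}$. Hence whp
$$X_N^\eta(x)\le\max_{|y-x|\le N^{-1/2}}X_N(y)_++o(1).$$
Suppose the centred maximum of either $X_N$ or $X_N^\eta$ is bounded above in probability for every profile. Then, as in Lemma 5, the two fields are interchangeable in $\Delta$.

**Gaussian-divisible matrices.** Fix $t\in(0,1)$. Let $\lambda$ and $\mu$ solve
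$$dx_k=\sqrt{\frac2{\beta N}}\,dB_k+\Big(\frac1N\sum_{j\ne k}\frac1{x_k-x_j}-\frac{x_k}2\Big)ds$$
with the same Brownian motions. Take $\mu$ stationary, and let $\lambda(0)$ be the spectrum of an independent Wigner matrix $H_0$, whose entries may be two-valued. Then $\lambda(t)$ is distributed as the spectrum of $e^{-t/2}H_0+\sqrt{1-e^{-t}}\,G$, with $G$ an independent GOE or GUE matrix.

Bourgade's homogenisation theorem ([Bou, Theorem 3.1]; see also [LS, Theorem 2.6] and [BLZ]) states that whp, for all bulk indices $k$,
$$\lambda_k(t)-\mu_k(t)=\frac1N\sum_jp(\bar\lambda_k,\bar\lambda_j)\big(\lambda_j(0)-\mu_j(0)\big)+O(N^{-2+\delta}),$$
where $p$ is an explicit smooth kernel. Choose $P$ with $\partial_2P=p$, and put $D=\nu^\lambda(0)-\nu^\mu(0)$ and $\tau(x)=\langle P(x,\cdot),D\rangle$. By rigidity,
$$\lambda_k(t)=T(\mu_k(t))+O(N^{-3/2}),\qquad T=\mathrm{id}+\tau/N.$$

Let $J$ be a compact bulk interval, and let $\chi_0\in C_c^\infty(-2,2)$ equal 1 near $J$. For $x\in J$ and bulk $k$, at time $t$,
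$$\log|Tx+i\eta-\lambda_k|=\log|x+i\eta-\mu_k|+\log\frac{Tx-T\mu_k}{x-\mu_k}+O\Big(\frac{N^{-3/2}}{|x+i\eta-\mu_k|}\Big).$$
By rigidity the errors sum to $o(1)$. Sum against $\chi_0$, and expand to first order in $\tau/N$. This gives $X^{\lambda,\eta}\circ T=X^{\mu,\eta}+h+o(1)$ uniformly on $J$, where
$$h(x)=-\int\chi_0(y)\log|x-y|\,(\tau\rho)'(y)\,dy+\int(1-\chi_0(y))\log|x-y|\,d\big(\nu^\lambda(t)-\nu^\mu(t)\big)(y).$$

The function $h$ depends continuously on the tight triple $\Theta_N=(D,\nu^\lambda(t),\nu^\mu(t))$. By Lemmas 5 and 6, (4.2) for $\lambda(t)$ will follow if
$$\mathbb E[\Omega(\Theta_N)\Delta(X^{\mu(t)}+h_1)]\approx0\tag{6.1}$$
for deterministic $h_1$ and for characters $\Omega$ built from polynomial test functions.

The operator $\mathcal Aq(x)=\int\frac{q'(x)-q'(y)}{x-y}\rho(y)dy-\frac x2q'(x)$ does not raise the degree of a polynomial $q$. For either process, Itô's formula and rigidity give
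$$\langle q,\nu(t)\rangle=\langle e^{t\mathcal A}q,\nu(0)\rangle+c(q)+\sqrt{\frac2{\beta N}}\sum_k\int_0^t(e^{(t-s)\mathcal A}q)'(\bar\lambda_k)\,dB_k(s)+o_{\mathbb P}(1),$$
with $c(q)$ deterministic. The stochastic integral is Gaussian, independent of the initial data, and the same for $\lambda$ and $\mu$. In particular $\Theta_N$ converges in law, and up to $o_{\mathbb P}(1)$ every such character has the form
$$e^{i\langle q_1,\nu^\lambda(0)\rangle}\,e^{i\langle q_2,\nu^\mu(0)\rangle}\,e^{i\langle q_3,\nu^\mu(t)\rangle}.$$
The first factor is independent of $\mu$. The process $\mu$ is reversible, so the conditional expectation of the second factor given $\mu(t)$ is a constant times $e^{i\langle e^{t\mathcal A}q_2,\nu^\mu(t)\rangle}$, up to $o_{\mathbb P}(1)$. Thus (6.1) follows from (4.4) for the Gaussian ensemble. This proves Theorem 1 for Gaussian-divisible matrices, both for $X_N$ and for $X_N^\eta$.

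**Moment matching.** A standardised real law with at least three points of support has moments $\alpha_4>1+\alpha_3^2$. Every pair with $\alpha_4\ge1+\alpha_3^2$ is attained by a bounded law [TV]. So, for small fixed $t$, there is a Gaussian-divisible $H'$ that matches four moments of $H$ off the diagonal and two on it. The two matrices have the same limit field $X$.

For a profile $f$, written in the variable $x$, put
$$\mathcal S=N^{-\delta}\log\sum_{x\in N^{-3}\mathbb Z}\exp\big(N^\delta(X_N^\eta(x)+f(x))\big).$$
This is within $o(1)$ of the maximum over the grid, and $X_N^\eta$ varies by $o(1)$ between neighbouring grid points.

Replace the entries of $H$ by those of $H'$, one at a time. Derivatives of $X_N^\eta$ with respect to an entry are polynomials in resolvent entries. Along the replacement, these entries are at most $N^{3\delta}$ with overwhelming probability, uniformly on the grid [EYY2, proof of Theorem 2.3]. They are always at most $\eta^{-1}$. So the first five derivatives of $F(\gamma(\mathcal S-m_N))$ are at most $N^{C\delta}$ with overwhelming probability, and polynomially bounded always.

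By Taylor's formula, the total change in its expectation is
$$O\big(N^2\cdot N^{-5/2+C\delta}+N\cdot N^{-3/2+C\delta}\big)=o(1).$$
The limit theorem therefore holds for $X_N^\eta$ under $H$, for every profile. By the regularisation step it holds for $X_N$. ∎
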